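\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\term}[1]{\textbf{\emph{#1}}}

\begin{document}

\title{Multiple ergodic averages along curves and weak continuity on webs.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the families of analytic functions $\g_1,\ldots,\g_k$ along which multiple ergodic averages are controlled by single averages, uniformly over all measure preserving flows. The only obstructions are linear relations among the $\g_i$ and among their exponentials. This follows from a theorem on webs. If $\vp_1,\ldots,\vp_n$ are analytic functions with pairwise independent differentials, then $\prod f_l\circ\vp_l$ depends weak-$*$ continuously on the bounded functions $f_l$ if and only if $\sum\Phi_l\circ\vp_l=0$ has only constant local solutions. This was known for $n=3$ by work of Joly, M\'etivier and Rauch, and for $n=4$ under additional hypotheses by work of Christ. We prove it for every $n$. As applications we obtain a Szemer\'edi theorem for curved patterns of any length, a correspondence principle for sets of real numbers that needs no thickening, and the answer to a question of Potts.
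\end{abstract}

\section{Introduction.}

\subsection{Uniform convergence for flows.}
Potts \cite{Po} proved that multiple ergodic averages of a flow along real polynomials converge in $L^2$. For an ergodic flow and $\R$-independent polynomials she identified the limit as the product of the integrals. Convergence was extended to commuting flows in \cite{Au} and to arbitrary F\o lner sequences in \cite{BLM}. These theorems treat one flow at a time. A fixed flow acts continuously on $L^2$ and so does not see oscillation at very fine scales. For this reason the combinatorial results of \cite{Po} concern neighborhoods of a set of real numbers and not the set itself. In this paper we prove estimates that hold for all flows at once, and we allow analytic functions in place of polynomials.

Let $U\subseteq\R^d$ be open and connected, and let $\g_1,\ldots,\g_k\colon U\to\R$ be real analytic. We always put $\g_0=0$. We call the family \term{non-resonant} if
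\begin{enumerate}
\item[(i)] it is \term{$\R$-independent}, that is, no nontrivial real linear combination of $\g_1,\ldots,\g_k$ is constant; and
\item[(ii)] for each $z\in\C\setminus\{0\}$, the functions $1,e^{z\g_1},\ldots,e^{z\g_k}$ are linearly independent over $\C$.
\end{enumerate}
For a flow $\{T_t\}$ write $T_tf=f\circ T_t$ and $A_rf=\frac1r\int_0^rT_tf\,dt$. We show:

\begin{theorem}\label{flows}
The family $\{\g_1,\ldots,\g_k\}$ is non-resonant if and only if the following holds. For every probability density $\psi$ on $U$ and every $\eps>0$ there exists $r>0$ such that
\begin{equation}\label{uniform}
\norm{\int_U\psi(s)\prod_{i=1}^kT_{\g_i(s)}f_i\,ds-\int_U\psi(s)\prod_{i=1}^kT_{\g_i(s)}A_rf_i\,ds}_{L^2(\mu)}\le\eps
\end{equation}
for every measure preserving flow $(X,\mu,\{T_t\})$ and all measurable $f_1,\ldots,f_k$ bounded by $1$.
\end{theorem}

Since $r$ does not depend on the flow, we may apply \eqref{uniform} to $\{T_{\lambda t}\}$. For every $\lambda>0$ this gives
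\begin{equation}\label{rate}
\norm{\int_U\psi(s)\prod_{i=1}^kT_{\lambda\g_i(s)}f_i\,ds-\prod_{i=1}^k\int f_i\,d\mu}_{2}\le\eps+\sum_{i=1}^k\norm{A_{\lambda r}f_i-\int f_i\,d\mu}_{2}.
\end{equation}
Thus for an ergodic flow the dilated averages converge to the product of the integrals, and their speed is governed by the speed in the mean ergodic theorem alone.

For entire functions, and in particular for polynomials, (ii) follows from (i). Indeed, after restricting to a generic line this is Borel's theorem \cite{Bor} that exponentials of entire functions with non-constant differences are linearly independent. Distinct positive powers $t^{a_1},\ldots,t^{a_k}$ are also non-resonant: continue analytically in $\log t$, and let $t\to\infty$ along a ray on which one exponential dominates. The family $\{\log(1+t),\log(1+2t)\}$ satisfies (i) but not (ii).

Estimates like \eqref{uniform} begin with Bourgain's work \cite{Bou} on $\{t,t^2\}$. They are known with a power gain for two independent polynomials \cite{DGR,CGL}, for two analytic functions \cite{Ch1}, and for any number of polynomials of distinct degrees \cite{KMPW,KMPWW}. The proofs for long patterns rest on PET induction, which needs polynomials.

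\subsection{Weak continuity on webs.}
Theorem \ref{flows} comes from a result in which there is no group action. Let $\Omega\subseteq\R^m$ be open, with $m\ge2$, and let $\vp_1,\ldots,\vp_n\colon\Omega\to\R$ be smooth. A point is \term{regular} if the differentials $d\vp_l$ are nonzero and pairwise linearly independent there. We call $(\vp_1,\ldots,\vp_n)$ a \term{web} if almost every point is regular. Write $\wk$ for weak-$*$ convergence in $L^\infty$. The web is \term{weakly continuous} if
\[
f_l^\nu\wk f_l\ \text{ in }L^\infty(\R)\text{ for each }l\quad\Longrightarrow\quad\prod_{l=1}^nf_l^\nu\circ\vp_l\wk\prod_{l=1}^nf_l\circ\vp_l\ \text{ in }L^\infty(\Omega).
\]
A \term{resonance} of an analytic web is an identity $\sum_l\Phi_l\circ\vp_l=0$ on a nonempty open set, where the $\Phi_l$ are real analytic functions on intervals and are not all constant. A resonance produces oscillating functions $e^{2\pi i\nu\Phi_l}$ whose product does not oscillate. Our main result is that there is no other obstruction.

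\begin{theorem}\label{webs}
A real analytic web, with any number of functions, is weakly continuous if and only if it has no resonance.
\end{theorem}

There is also a version for smooth webs. A \term{formal solution} at $p$ is a tuple of formal power series $\xi_l$, centered at $\vp_l(p)$, such that
\begin{equation}\label{res}
\sum_{l=1}^n(\xi_l\circ\vp_l)\,d\vp_l=0
\end{equation}
as a formal series at $p$. It is a \term{formal resonance} if it is real and its constant terms are not all zero.

\begin{theorem}\label{smooth}
If a smooth web has no formal resonance at almost every point, then it is weakly continuous.
\end{theorem}

For $n\le2$ weak continuity is a change of variables. For three functions in the plane it is the trilinear compensated compactness theorem of Joly, M\'etivier and Rauch \cite{JMR}, which arose in nonlinear geometric optics. Christ sought a bound for $\int\chi\prod f_l\circ\vp_l$, with $\chi$ a cutoff, by a power of a negative order Sobolev norm. He proved one for planar webs with $n=3$ in \cite{Ch1}, and with $n=4$ under auxiliary hypotheses in \cite{Ch2,Ch3}. To our knowledge, weak continuity under the necessary hypothesis alone was not known for any $n\ge4$, and for $n\ge5$ only special webs such as the polynomial ones above had been treated.

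Theorem \ref{webs} shows that, in the absence of resonances, this integral tends to zero with $\min_l\norm{f_l}_{H^{-1}}$, uniformly over $f_l$ bounded by $1$. Our proof uses compactness and gives no rate. In particular we do not recover the power gains of the papers just cited, and we do not prove a power gain for general $n$.

\subsection{Application.}
The first consequence extends Bourgain's nonlinear Roth theorem \cite{Bou} to curved patterns of any length. We write $|E|$ for Lebesgue measure.

\begin{theorem}\label{szem}
Let $\g_1,\ldots,\g_k$ be continuous on $[0,1]$, zero at $0$, and analytic and non-resonant on $(0,1)$. For every $\delta>0$ there exists $c>0$ such that every measurable $E\subseteq[0,1]$ with $|E|\ge\delta$ satisfies
\[
\bigl|\{(x,t)\in[0,1]^2\colon x,\,x+\g_1(t),\ldots,x+\g_k(t)\in E\}\bigr|\ge c.
\]
In particular $E$ contains such a pattern with $t\ge c/2$.
\end{theorem}

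For example, this applies to $\{t,\sin t,e^t-1,te^t\}$, and to any number of distinct positive real powers of $t$.

Now let $E\subseteq\R$ be measurable, and let $D^*(E)=\limsup_{|I|\to\infty}|E\cap I|/|I|$ be its \term{upper Banach density}, where $I$ runs over intervals. The correspondence principle of \cite{FKW}, and its refinement in \cite{Po}, replace $E$ by an arbitrarily small neighborhood of $E$. Along non-resonant families this is unnecessary.

\begin{theorem}\label{corr}
Suppose $D^*(E)>0$. There exist an ergodic flow $(X,\mu,\{T_t\})$ on a Lebesgue space and a function $f\colon X\to[0,1]$ with $\int f\,d\mu\ge D^*(E)$ such that, for every non-resonant family $\{\g_1,\ldots,\g_k\}$ and almost every $s\in U$,
\[
D^*\Bigl(\bigcap_{i=0}^k\bigl(E-\g_i(s)\bigr)\Bigr)\ge\int\prod_{i=0}^kT_{\g_i(s)}f\,d\mu.
\]
\end{theorem}

Together with \eqref{rate}, this gives the optimal lower bound at every large scale.

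\begin{theorem}\label{scales}
Suppose $D^*(E)>0$, the family $\{\g_1,\ldots,\g_k\}$ is non-resonant, $S\subseteq U$ has positive measure, and $\eps>0$. For every sufficiently large $\lambda$ there exists $s\in S$ with
\[
D^*\Bigl(\bigcap_{i=0}^k\bigl(E-\lambda\g_i(s)\bigr)\Bigr)>D^*(E)^{k+1}-\eps.
\]
\end{theorem}

A set $R\subseteq\R^d$ is \term{syndetic} if $R+C=\R^d$ for some compact $C$. For polynomial families of flow complexity $0$ or $1$, Potts \cite[Theorem 1.6]{Po} showed that neighborhoods of $E$ attain the optimal lower bound along a syndetic set. She asked whether $E$ itself does. Complexity $0$ means $\R$-independence. The answer is yes in that case, and no in general.

\begin{theorem}\label{question}
\emph{(a)} If $p_1,\ldots,p_k\colon\R^d\to\R$ are $\R$-independent polynomials, $D^*(E)>0$ and $\eps>0$, then
\[
\bigl\{s\colon D^*\bigl(E\cap(E-p_1(s))\cap\cdots\cap(E-p_k(s))\bigr)>D^*(E)^{k+1}-\eps\bigr\}
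\]
is syndetic.

\emph{(b)} For the family $\{t,3t,t^2\}$, which has flow complexity $1$, there exist $E$ with $D^*(E)=1/2$ and $\eps>0$ for which this set is finite.
\end{theorem}

\subsection{Guide to the paper.}
Section \ref{background} collects background. In Section \ref{regularity} we show that if measurable functions solve \eqref{res} on a set of positive measure, then there are formal solutions at almost every point of that set. The proof is an iteration in the style of Campanato \cite{Ca}. Its main point is that the equation prevents the exceptional sets from growing from one scale to the next.

In Section \ref{products} we prove Theorems \ref{webs} and \ref{smooth} by induction on $n$. At a single frequency scale we attach to each function its semiclassical measure (see \cite{Ge,Ta}). Weak continuity for $n-1$ functions forces any correlation of $n$ functions to come from atoms of these measures, and the atoms solve \eqref{res}. The use of defect measures and of a splitting into frequency scales goes back to \cite{JMR}. Passing to one fewer function by the Cauchy--Schwarz inequality, and then studying an equation for the local frequencies, is the plan followed for $n=4$ in \cite{Ch2}.

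Section \ref{curves} contains the proof of Theorem \ref{flows}, and Section \ref{lower} the proofs of Theorems \ref{szem}, \ref{scales} and \ref{question}. Theorem \ref{corr} is proved in Appendix \ref{appendix}.

\section{Background.}\label{background}

\subsection{The setting.}
Flows are jointly measurable and act on probability spaces. We write $e(t)=e^{2\pi it}$, and $B_r$ for the ball of radius $r$ about the origin. The index $\nu$ of a sequence is often suppressed.

We use three standard facts about weak-$*$ convergence. Bounded sequences in $L^\infty$ have convergent subsequences. If $u^\nu\wk u$ and $|u^\nu|^2\wk w$, then $|u|^2\le w$ almost everywhere. Finally, translating $u^\nu$ by vectors tending to zero does not change its limit, because translation is strongly continuous on $L^1$.

We also use the following consequence of compactness in the space of polynomials:
\begin{equation}\label{remez}
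\sup_{B_1}|b|\le C_{D,m}\sup_Y|b|\qquad\text{if }\deg b\le D,\quad Y\subseteq B_1\subset\R^m,\quad|Y|\ge|B_1|/3.
\end{equation}

\subsection{Two functions.}
Near a regular point any two functions of a web can be completed to a coordinate system. The next lemma then applies to them.

\begin{lemma}\label{two}
Let $B\subset\R^m$ be a ball, and let $\Psi=(\psi_1,\ldots,\psi_m)$ be a diffeomorphism defined near $\overline B$. Let $J$ be a compact interval in the interior of $\psi_1(B)$.
\begin{enumerate}
\item[(a)] There exist $c,C>0$ such that, for all $\Psi'$ sufficiently close to $\Psi$ in $C^1(\overline B)$,
\[
\int_B|g(\psi_1')\,h(\psi_2')|\le C\norm g_1\norm h_1\quad\text{and}\quad\int_B|g(\psi_1')|\ge c\int_J|g|.
\]
\item[(b)] If $\Psi^\nu\to\Psi$ in $C^1(\overline B)$, $g^\nu\wk g$ and $h^\nu\wk h$, then $g^\nu(\psi_1^\nu)h^\nu(\psi_2^\nu)\wk g(\psi_1)h(\psi_2)$ in $L^\infty(B)$.
\end{enumerate}
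\end{lemma}

\begin{proof}
Change variables by $\Psi'$ or $\Psi^\nu$. The Jacobians are bounded above and below, and $\Psi'(B)$ contains any given compact subset of $\Psi(B)$ once $\Psi'$ is close to $\Psi$. This gives (a). For $\chi\in L^1(B)$, the densities of the push-forwards of $\chi\,dp$ under $\Psi^\nu$ converge in $L^1$. Also $g^\nu\otimes h^\nu\wk g\otimes h$, since tensor products span a dense subspace of $L^1$. This gives (b).
\end{proof}

\subsection{Formal solutions of analytic webs.}
The following lemma is Abel's method of elimination; see \cite{PP}.

\begin{lemma}\label{abel}
At a regular point of an analytic web, the formal solutions form a finite dimensional space, and they all converge.
\end{lemma}

\begin{proof}
Take the point to be the origin, and fix $l$. Choose analytic vector fields $V$ and $V_j$, $j\ne l$, with $V_j\vp_j=0$ identically and with $V\vp_l$ and $V_j\vp_l$ nonzero at the origin. Contract \eqref{res} with $V$ and then apply all the $V_j$. The result is a linear relation, with analytic coefficients, among the series $\xi_q^{(i)}\circ\vp_q$ with $i\le n-1$. The coefficient of $\xi_q^{(n-1)}\circ\vp_q$ is $V\vp_q\prod_{j\ne l}V_j\vp_q$. This vanishes identically for $q\ne l$ and is nonzero for $q=l$.

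Hence the vector $u=(\xi_q^{(i)}\circ\vp_q)_{q\le n,\,i\le n-2}$ satisfies $du=\mathcal Au$, where $\mathcal A$ is a fixed matrix of analytic $1$-forms. Contract with the Euler field and separate homogeneous parts to get $ku_k=\sum_{i=1}^k\mathcal A_iu_{k-i}$. In the $\ell^1$ norm of the coefficients we have $\|\mathcal A_i\|\le CR^i$ for some $C$ and $R$. So $u$ is determined by $u_0$, and $\|u_k\|\le((1+C)R)^k\|u_0\|$ by induction. Thus each $\xi_l\circ\vp_l$ converges, and since $d\vp_l\ne0$, so does $\xi_l$.
\end{proof}

\section{Measurable solutions give formal solutions.}\label{regularity}

In this section the web is smooth and may have resonances. We prove:

\begin{proposition}\label{measurable}
Let $\xi_1,\ldots,\xi_n\colon\R\to\R$ be Borel functions, and let $G$ be the set of regular points at which \eqref{res} holds. At almost every $p\in G$ there is a real formal solution with constant terms $\xi_l(\vp_l(p))$.
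\end{proposition}

\subsection{Normalization.}
Almost every $p\in G$ is a density point of $G$ such that each $\xi_l$ is approximately continuous at $\vp_l(p)$. Fix such a point. After affine changes of variable we may assume that $p=0$, that $\vp_l(0)=0$, and that the linear forms $L_l=d\vp_l(0)$ have norm at most $1/2$.

Choose a vector $w$ with $L_lw\ne0$ for all $l$, and put $a_l=\partial_w\vp_l$. Then
\begin{equation}\label{scalar}
\sum_la_l\cdot(\xi_l\circ\vp_l)=0\ \text{ on }G,\qquad a_l(0)\ne0.
\end{equation}
Let $\vp_l^r(p)=\vp_l(rp)/r$. As $r\to0$ we have $\vp_l^r\to L_l$ in $C^1(\overline{B_1})$. For small $r$, the map $\vp_l^r$ sends $B_\rho$ into $[-\rho,\rho]$ for all $\rho\le1$.

Choose $\sigma\in(0,1)$ with $[-2\sigma,2\sigma]\subset L_l(B_1)$ for all $l$, and set $\theta=\sigma^2$. By Lemma \ref{two} there are $c,C>0$ such that for all small $r$, all $j\ne l$, and all measurable $Y,Z\subseteq[-1,1]$,
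\begin{align}
|\{p\in B_1\colon\vp_l^r(p)\in Y,\ \vp_j^r(p)\in Z\}|&\le C|Y||Z|,\label{upper}\\
|\{p\in B_1\colon\vp_l^r(p)\in Y\}|&\ge c|Y|\quad\text{if }Y\subseteq[-\sigma,\sigma].\label{lowerbd}
\end{align}
Fix $\kappa\in(0,1)$ with $2nC\kappa\le\min(c,|B_1|/2)$.

Let $D\ge n$ be an integer. Below, $P=(P_1,\ldots,P_n)$ denotes a tuple of real polynomials of degree at most $D$, and $\|P\|$ is the largest absolute value of a coefficient. For $\omega>0$, we say that $(P,\omega)$ \term{fits at scale $r$} if
\[
|\{y\in[-r,r]\colon|\xi_l(y)-P_l(y)|>\omega\}|\le\kappa r\quad\text{for all }l.
\]

\subsection{Improving the fit.}

\begin{lemma}\label{step}
There exist $K,r_0>0$ with the following property. Suppose that $r\le r_0$, that $(P,\omega)$ fits at scale $r$, and that $\|P\|r^{D+3/4}\le\omega$. Then there is a tuple $P'$ such that $(P',\theta^{D+1/2}\omega)$ fits at scale $\theta r$, and $|P_l'-P_l|\le K\omega$ on $[-\theta r,\theta r]$ for all $l$.
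\end{lemma}

\begin{proof}
Take any sequence of triples $(r,P,\omega)$ that satisfy the last two hypotheses, with $r\to0$. It suffices to prove the conclusion along a subsequence, with a constant $K$ that does not depend on the sequence. Put
\[
R_l(y)=\frac{(\xi_l-P_l)(ry)}{\omega},\qquad Z_l=\{y\in[-1,1]\colon|R_l(y)|>1\},
\]
and $G_r=\{p\in B_1\colon rp\in G\}$. Then $|Z_l|\le\kappa$ and $|B_1\setminus G_r|\to0$.

Near the origin, $\sum a_l\cdot(P_l\circ\vp_l)$ has $C^{D+1}$ norm $O(\|P\|)$. Moreover $\|P\|r^{D+1}/\omega\le r^{1/4}$. So by \eqref{scalar} and Taylor's theorem there is a polynomial $b_r$ of degree at most $D$ with
\begin{equation}\label{rescaled}
\sum_la_l(rp)\,R_l(\vp_l^r(p))=b_r(p)+O(r^{1/4})\qquad(p\in G_r).
\end{equation}
By \eqref{upper}, the set of $p\in B_1$ with $\vp_l^r(p)\in Z_l$ for some $l$ has measure at most $2nC\kappa\le|B_1|/2$. Off this set the left side of \eqref{rescaled} is bounded. By \eqref{remez}, for small $r$ the polynomials $b_r$ are bounded on $B_1$ by a constant depending only on the web and $D$. Pass to a subsequence with $b_r\to b$.

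\emph{Step 1: the exceptional sets shrink.} By \eqref{rescaled} there is a constant $K$, again depending only on the web and $D$, such that the following holds for small $r$. If $p\in G_r$ and $\vp_j^r(p)\notin Z_j$ for all $j\ne l$, then $|R_l(\vp_l^r(p))|\le K$. Let
\[
Y_l=\{y\in[-\sigma,\sigma]\colon|R_l(y)|>K\}.
\]
A point $p\in B_1$ with $\vp_l^r(p)\in Y_l$ either lies outside $G_r$ or has $\vp_j^r(p)\in Z_j$ for some $j\ne l$. By \eqref{upper} and \eqref{lowerbd},
\[
c|Y_l|\le|B_1\setminus G_r|+nC\kappa|Y_l|\le|B_1\setminus G_r|+\tfrac c2|Y_l|.
\]
Hence $|Y_l|\to0$. Let $\widetilde R_l$ equal $R_l$ on $[-\sigma,\sigma]\setminus Y_l$ and $0$ elsewhere. These functions are bounded by $K$. So \eqref{rescaled} gives
\begin{equation}\label{l2}
\sum_la_l(0)\,\widetilde R_l\circ\vp_l^r\longrightarrow b\quad\text{in }L^2(B_\sigma),
\end{equation}
because the convergence holds boundedly and in measure.

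\emph{Step 2: the weak limits are polynomials.} Pass to a subsequence with $\widetilde R_l\wk Q_l$, so that $|Q_l|\le K$. By \eqref{l2} and Lemma \ref{two}(b),
\begin{equation}\label{limit}
\sum_la_l(0)\,Q_l\circ L_l=b\quad\text{on }B_\sigma.
\end{equation}
Fix $l$. For each $j\ne l$ choose $v_j$ with $L_jv_j=0$ and $L_lv_j\ne0$. Apply $\prod_{j\ne l}\partial_{v_j}$ to \eqref{limit} in the sense of distributions. We find that $Q_l^{(n-1)}\circ L_l$ is a polynomial of degree at most $D-n+1$ on $B_\sigma$. So on $L_l(B_\sigma)$, which contains $[-2\theta,2\theta]$, the function $Q_l$ agrees almost everywhere with a polynomial $\overline Q_l$ of degree at most $D$.

\emph{Step 3: the convergence is strong.} Let $W_l=\widetilde R_l-Q_l$, so that $W_l\wk0$. For the fixed bounded function $Q_l$ we have $Q_l\circ\vp_l^r\to Q_l\circ L_l$ in $L^2(B_\sigma)$, as one sees by approximating with continuous functions. Thus \eqref{l2} and \eqref{limit} give
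\[
\sum_la_l(0)\,W_l\circ\vp_l^r\longrightarrow0\quad\text{in }L^2(B_\sigma).
\]
Expand the square of the norm. The cross terms tend to zero by Lemma \ref{two}(b). Therefore $\int_{B_\sigma}|W_l\circ\vp_l^r|^2\to0$ for each $l$. By Lemma \ref{two}(a), $W_l\to0$ in $L^2([-\theta,\theta])$.

It follows that $R_l\to\overline Q_l$ in measure on $[-\theta,\theta]$, where $|\overline Q_l|\le K$. Far enough along the subsequence, $P_l'(y)=P_l(y)+\omega\overline Q_l(y/r)$ has the required properties.
\end{proof}

\subsection{Iteration.}

\begin{proof}[Proof of Proposition \ref{measurable}]
Let $\omega_0=1+\max_l|\xi_l(0)|$. By approximate continuity, $(0,\omega_0)$ fits at every sufficiently small scale $\rho\le\min(1,r_0)$. Put
\[
\rho_k=\theta^k\rho,\qquad M=\omega_0\rho^{-D-1/2},\qquad\omega_k=M\rho_k^{D+1/2}.
\]
Starting from $P^0=0$, we use Lemma \ref{step} to construct $P^k$ such that $(P^k,\omega_k)$ fits at scale $\rho_k$. At each step, the coefficients of $y^j$ in $P^{k+1}-P^k$ are at most
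\begin{equation}\label{coeff}
K'\omega_k\rho_k^{-j}=K'M\rho_k^{D+1/2-j},
\end{equation}
where $K'$ depends only on $K,\theta,D$. Summing over the preceding steps gives $\|P^k\|\le K''M\rho^{1/2}$, with $K''$ independent of $k$ and $\rho$. If we choose $\rho$ so that $K''\rho^{3/4}\le1$, then $\|P^k\|\rho_k^{D+3/4}\le\omega_k$. So the construction continues indefinitely.

By \eqref{coeff}, the $P^k$ converge to a tuple $P$, and $P-P^k=O(\rho_k^{D+1/2})$ on $[-\rho_k,\rho_k]$. Hence
\[
\xi_l-P_l=O(\rho_k^{D+1/2})\ \text{ on }[-\rho_k,\rho_k],\text{ outside a set of measure at most }\kappa\rho_k.
\]
Approximate continuity gives $P_l(0)=\xi_l(0)$. Now use the full equation \eqref{res} on $G$, together with \eqref{upper}. For large $k$, the smooth $1$-form $\sum(P_l\circ\vp_l)\,d\vp_l$ is $O(\rho_k^{D+1/2})$ on at least a third of $B_{\rho_k}$. By \eqref{remez}, its Taylor polynomial of degree $D$ is $O(\rho_k^{D+1/2})$ on all of $B_{\rho_k}$, and so it is zero.

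Let $\mathcal S_D$ be the affine space of tuples of degree at most $D$ that have constant terms $\xi_l(0)$ and solve \eqref{res} through order $D$. We have shown that $\mathcal S_D$ is nonempty for every $D\ge n$. Truncation maps $\mathcal S_{D+1}$ to $\mathcal S_D$. An inverse system of nonempty finite dimensional affine spaces has a nonempty limit, since the images in each space stabilize. An element of the limit is the required formal solution.
\end{proof}

\section{Products are controlled by resonances.}\label{products}

We prove Theorem \ref{smooth} by induction on $n$. The cases $n\le2$ follow from Lemma \ref{two}. In Sections \ref{onescale} and \ref{allscales} we fix a web with $n\ge3$ that has no formal resonance at almost every point. Each subfamily of $n-1$ functions has the same property, so by induction each of them is weakly continuous.

\subsection{A single frequency scale.}\label{onescale}

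\begin{proposition}\label{single}
Let $N=N_\nu\to\infty$, and let $h_l=h_l^\nu\colon\R\to\C$ be bounded by $1$ and $N$-Lipschitz. Suppose that for some fixed $i$ the Fourier transform of $h_i$ vanishes on $(-N/2,N/2)$. Then $\prod_lh_l\circ\vp_l\wk0$.
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence.

\emph{Step 1: limiting objects.} By a diagonal argument, we may assume that for all rational $a\in\R^n$ and all rational $\alpha$,
\begin{equation}\label{defc}
\prod_lh_l\bigl(\vp_l(p)+a_l/N\bigr)\wk c_p(a),\qquad h_l(y+\alpha/N)\overline{h_l(y)}\wk r_{l,y}(\alpha).
\end{equation}
The left sides are Lipschitz in $a$ and $\alpha$, uniformly in $\nu$, $p$ and $y$. So for almost every $p$ and $y$, the limits extend to Lipschitz functions of real $a$ and $\alpha$, and \eqref{defc} holds for all real values. Approximating by step functions, we see that it also holds when $a$ is a continuous function of $p$. Each identity or inequality below is first obtained almost everywhere for a countable dense set of parameters, and then for all parameters by continuity. We must show that $c_p(0)=0$ almost everywhere.

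Translating $y$ by $\alpha'/N$ gives
\begin{equation}\label{pair}
h_l(y+\alpha/N)\overline{h_l(y+\alpha'/N)}\wk r_{l,y}(\alpha-\alpha').
\end{equation}
So $r_{l,y}$ is positive definite. By Bochner's theorem, $r_{l,y}(\alpha)=\int e(\alpha\xi)\,d\tau_{l,y}(\xi)$ for a finite positive measure $\tau_{l,y}$, which depends measurably on $y$.

Choose an even Schwartz function $\vartheta$ such that $\widehat\vartheta\ge0$, $\widehat\vartheta(0)=1$, and $\widehat\vartheta$ is supported in $[-1/4,1/4]$. Then $\int\vartheta(\alpha)h_i(y+\alpha/N)\,d\alpha=0$. Multiply by $\overline{h_i(y)}$ and pass to the limit to get $\int\widehat\vartheta\,d\tau_{i,y}=0$. Thus
\begin{equation}\label{nozero}
\tau_{i,y}(\{0\})=0\quad\text{for almost every }y.
\end{equation}

For $v\in\R^m$ we have $\vp_l(p+v/N)=\vp_l(p)+d\vp_l(p)v/N+O(N^{-2})$ locally uniformly. Since $h_l$ is $N$-Lipschitz, translating $p$ by $v/N$ in \eqref{defc} gives
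\begin{equation}\label{invariance}
c_p\bigl(a+d\vp(p)v\bigr)=c_p(a),\qquad\text{where }d\vp(p)v=(d\vp_l(p)v)_{l\le n}.
\end{equation}

\emph{Step 2: $c_p$ is the Fourier transform of a measure.} Fix $j$. Take finitely many $a^k\in\R^n$ with $a^k_j=0$, and complex numbers $t_k$. Put
\[
H(p)=\sum_kt_k\prod_{l\ne j}h_l\bigl(\vp_l(p)+a^k_l/N\bigr).
\]
Then $(h_j\circ\vp_j)H\wk\sum_kt_kc_p(a^k)$. Each term in the expansion of $|H|^2$ is a product over $l\ne j$ of functions of the form \eqref{pair}, composed with $\vp_l$. The subfamily that omits $\vp_j$ is weakly continuous, so
\[
|H|^2\wk\sum_{k,k'}t_k\overline{t_{k'}}\prod_{l\ne j}r_{l,\vp_l(p)}(a_l^k-a_l^{k'}).
\]
Write $M_{j,p}=\bigotimes_{l\ne j}\tau_{l,\vp_l(p)}$. As $|h_j|\le1$, for almost every $p$ we obtain
\[
\Bigl|\sum_kt_kc_p(a^k)\Bigr|^2\le\int\Bigl|\sum_kt_k\,e\Bigl(\sum_{l\ne j}a_l^k\xi_l\Bigr)\Bigr|^2dM_{j,p}.
\]
By the Riesz representation theorem there exists $F\in L^2(M_{j,p})$ with
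\[
c_p(a)=\int e\Bigl(\sum_{l\ne j}a_l\xi_l\Bigr)F\,dM_{j,p}\qquad\text{whenever }a_j=0.
\]
Choose $w$ with $d\vp_j(p)w=1$. By \eqref{invariance}, $c_p(a)=c_p(a-a_j\,d\vp(p)w)$ for every $a$. Therefore
\[
c_p(a)=\int e(a\cdot\xi)\,d\beta_p(\xi),
\]
where $\beta_p$ is the finite complex measure on $\R^n$ obtained by lifting $F\,dM_{j,p}$ to the graph $\xi_j=-\sum_{l\ne j}\xi_l\,d\vp_l(p)w$. By uniqueness of Fourier transforms, $\beta_p$ does not depend on $j$. We conclude that for every $j$,
\begin{equation}\label{ac}
\text{the projection of $|\beta_p|$ to the coordinates $l\ne j$ is $\ll M_{j,p}$.}
\end{equation}
Also \eqref{invariance} says that $e\bigl(\sum\xi_l\,d\vp_l(p)v\bigr)\beta_p=\beta_p$ for all $v$. So $\beta_p$ is carried by the subspace
\[
\mathcal N_p=\Bigl\{\xi\in\R^n\colon\sum_l\xi_l\,d\vp_l(p)=0\Bigr\}.
\]

\emph{Step 3: $\beta_p$ is carried by atoms.} Let $p$ be regular. Fix $l$ and any $j\ne l$, and choose $v$ with $d\vp_j(p)v=0$ and $d\vp_l(p)v\ne0$. The projection of $\mathcal N_p$ to the coordinates other than $j$ lies in the hyperplane $\sum_{q\ne j}\xi_q\,d\vp_q(p)v=0$. On this hyperplane, $\xi_l$ is determined by the remaining coordinates. By Fubini's theorem, the part of the hyperplane where $\xi_l$ is not an atom of $\tau_{l,\vp_l(p)}$ is $M_{j,p}$-null. By \eqref{ac}, for $|\beta_p|$-almost every $\xi$, each coordinate $\xi_l$ is an atom of $\tau_{l,\vp_l(p)}$.

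After changing the measures on a null set of $y$, the set $\{(y,\xi)\colon\tau_{l,y}(\{\xi\})>0\}$ is Borel, and its sections are countable. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Ke}, it is covered by the graphs of countably many Borel functions $\R\to\R$.

Suppose that $c_p(0)\ne0$ on a set of positive measure. There $\beta_p\ne0$, so some point of $\mathcal N_p$ has all its coordinates at atoms. By \eqref{nozero}, its $i$-th coordinate is nonzero. There are only countably many ways to choose one of the Borel functions for each $l$. So for one such choice $\xi_1,\ldots,\xi_n$, we have
\[
\sum_l\xi_l(\vp_l(p))\,d\vp_l(p)=0\quad\text{and}\quad\xi_i(\vp_i(p))\ne0
\]
on a set of positive measure. By Proposition \ref{measurable}, there is a formal resonance at almost every point of that set. This contradicts our hypothesis.
\end{proof}

\subsection{Summing over the scales.}\label{allscales}

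\begin{proof}[Proof of Theorem \ref{smooth}]
By density in $L^1(\Omega)$, it suffices to test against $\chi\in C_c^\infty(B)$, where $B$ is a ball so small that Lemma \ref{two} applies to every pair $\vp_i,\vp_j$. Put
\[
\Lambda(f_1,\ldots,f_n)=\int\chi\prod_lf_l\circ\vp_l.
\]
We may assume that all the $f_l$ are bounded by $1$ and supported in a fixed compact interval. Constants below depend only on this interval, $\chi$, and the web.

Fix a smooth function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $S_k$ be the Fourier multiplier whose symbol is its dilate by $2^k$. The $S_k$ are uniformly bounded on $L^1$ and $L^\infty$. Write $\Lambda(S_kf)=\Lambda(S_kf_1,\ldots,S_kf_n)$, and note that $\Lambda(S_kf)\to\Lambda(f)$ as $k\to\infty$. If $f_l^\nu\wk f_l$ for each $l$, then for fixed $k$ we have $S_kf_l^\nu\to S_kf_l$ pointwise and boundedly. Hence $\Lambda(S_kf^\nu)\to\Lambda(S_kf)$. It therefore suffices to prove that
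\begin{equation}\label{tail}
\sup_f\sum_{k>k_0}\bigl|\Lambda(S_kf)-\Lambda(S_{k-1}f)\bigr|\longrightarrow0\quad\text{as }k_0\to\infty.
\end{equation}

The $k$-th difference is a sum of $n$ terms. In the $i$-th term, the $i$-th entry is $(S_k-S_{k-1})f_i$, and every other entry is $S_kf_l$ or $S_{k-1}f_l$. Let $K$ be a large constant, and replace those other entries, one at a time, by $S_{k-K}f_l$.

After all the replacements, the term that remains is $O(2^{-k})$. To see this, write each entry as a Fourier integral. The Fourier transforms have $L^1$ norm $O(2^k)$. The frequencies satisfy $2^{k-1}\le|\xi_i|\le2^{k+1}$ and $|\xi_l|\le2^{k-K+1}$ for $l\ne i$. If $K$ is large, the phase $\sum\xi_l\vp_l$ has gradient at least a constant times $2^k$ on $B$, and all its derivatives are $O(2^k)$. Integrating by parts $n+1$ times gives the bound.

Each replacement leaves an error $\Lambda(M_1f_1,\ldots,M_nf_n)$. Here $M_i=S_k-S_{k-1}$, and for one $j\ne i$ the operator $M_j$ is $S_k-S_{k-K}$ or $S_{k-1}-S_{k-K}$. Every other $M_l$ is one of $S_k,S_{k-1},S_{k-K}$. Fix $f_l$ for $l\ne i,j$, and regard the error as a bilinear form $\mathcal B(f_i,f_j)$.

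Each $M_l$ sends functions bounded by $1$ to functions that are $O(1)$ and have Lipschitz constant $O(2^k)$. The symbol of $M_i$ vanishes on $(-2^{k-1},2^{k-1})$. By Proposition \ref{single} with $N=2^k$, there are numbers $\eps_k\to0$, independent of the $f_l$, such that
\[
|\mathcal B(g,g')|\le\eps_k\norm g_\infty\norm{g'}_\infty.
\]
By Lemma \ref{two}(a), we also have $|\mathcal B(g,g')|\le C\norm g_1\norm{g'}_1$. Bilinear Riesz--Thorin interpolation gives
\[
|\mathcal B(g,g')|\le C\eps_k^{1/2}\norm g_2\norm{g'}_2.
\]
The symbol of $\Delta_k=S_{k+1}-S_{k-K-1}$ equals $1$ on the supports of the symbols of $M_i$ and $M_j$. Hence $\mathcal B(f_i,f_j)=\mathcal B(\Delta_kf_i,\Delta_kf_j)$. By Plancherel's theorem, $\sum_k\norm{\Delta_kf_l}_2^2\le C\norm{f_l}_2^2\le C'$. By the Cauchy--Schwarz inequality, the sum in \eqref{tail} is
\[
O\Bigl(2^{-k_0}+\sup_{k>k_0}\eps_k^{1/2}\Bigr).
\]
This proves \eqref{tail} and completes the induction.
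\end{proof}

\subsection{Analytic webs.}

\begin{proof}[Proof of Theorem \ref{webs}]
By Lemma \ref{abel}, a formal resonance at a regular point converges. Suitable primitives $\Phi_l$ of the $\xi_l$ then form a resonance. So a web without resonances is weakly continuous by Theorem \ref{smooth}.

Conversely, suppose $\sum\Phi_l\circ\vp_l=0$ on a ball $B$, with $\Phi_i$ non-constant. After shrinking $B$, each $\vp_l(B)$ lies in a compact interval $J_l$ on which $\Phi_l$ is analytic. Put $f_l^\nu=\one_{J_l}e(\nu\Phi_l)$. Since $\Phi_i'$ has finitely many zeros in $J_i$, we have $f_i^\nu\wk0$. The other sequences converge along a subsequence. But $\prod f_l^\nu\circ\vp_l=1$ on $B$, so the web is not weakly continuous.
\end{proof}

\begin{remark}
Compensated compactness is usually stated with vector fields. Let $m=2$, and let $V_l$ be a nonvanishing smooth vector field tangent to the level curves of $\vp_l$. Suppose that $u_l^\nu\wk u_l$ in $L^\infty(\Omega)$ and that $V_lu_l^\nu$ is bounded in $L^\infty(\Omega)$. If the web is weakly continuous, then $\prod u_l^\nu\wk\prod u_l$. Indeed, on a ball of radius $\rho$ in a fixed compact subset of the regular set, $u_l^\nu$ is within $O(\rho)$ of a function of $\vp_l$, uniformly in $\nu$.
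\end{remark}

\section{Averages along curves.}\label{curves}

\subsection{The web of a family.}
To the family $\{\g_1,\ldots,\g_k\}$ we attach the functions $\vp_i(x,s)=x+\g_i(s)$, $0\le i\le k$, on $\R\times U$. The eigenvector argument in the next lemma is the one used in \cite{MPP} for webs with an infinitesimal symmetry.

\begin{lemma}\label{criterion}
If $\{\g_1,\ldots,\g_k\}$ is non-resonant, then $(\vp_0,\ldots,\vp_k)$ is a weakly continuous web.
\end{lemma}

\begin{proof}
By (i), each $\g_i-\g_j$ with $i\ne j$ is non-constant. By analyticity, almost every point is regular. At a regular point, consider the space of complex formal solutions of \eqref{res}. By Lemma \ref{abel}, it is finite dimensional and consists of analytic germs. Differentiating \eqref{res} in $x$ shows that it is invariant under $(\xi_i)\mapsto(\xi_i')$.

If the space is nonzero, it contains an eigenvector $\xi_i(y)=c_ie^{zy}$ with $(c_0,\ldots,c_k)\ne0$. The $dx$ component of \eqref{res} gives $\sum_{i=0}^kc_ie^{z\g_i}=0$ on an open set, and hence on $U$. If $z\ne0$, this contradicts (ii). If $z=0$, it says that $\sum c_i=0$, so $(c_1,\ldots,c_k)\ne0$. The other components of \eqref{res} then give $\sum c_i\,d\g_i=0$, and the real or imaginary part of this contradicts (i). So there are no formal resonances at regular points, and Theorem \ref{smooth} applies.
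\end{proof}

Thus, for a non-resonant family and $\psi\in L^1(U)$, the form
\begin{equation}\label{form}
\Lambda_\psi(g_0,\ldots,g_k)=\int_0^1\int_U\psi(s)\prod_{i=0}^kg_i(x+\g_i(s))\,ds\,dx
\end{equation}
is jointly continuous along weak-$*$ convergent sequences in $L^\infty(\R)$.

\subsection{Proof of Theorem \ref{flows}.}
Suppose the family is non-resonant. For functions on $\R$, let $A_r$ denote the average for the translation flow. We claim that
\begin{equation}\label{line}
\eta(r):=\sup_{|g_i|\le1}\bigl|\Lambda_\psi(g_0,g_1,\ldots,g_k)-\Lambda_\psi(g_0,A_rg_1,\ldots,A_rg_k)\bigr|\longrightarrow0
\end{equation}
as $r\to0$. If not, there are $r_\nu\to0$ and $g_i^\nu\wk g_i$ along which the difference stays away from zero. The adjoints of $A_{r_\nu}$ converge strongly to the identity on $L^1$, so $A_{r_\nu}g_i^\nu\wk g_i$ as well. Then both terms tend to $\Lambda_\psi(g_0,\ldots,g_k)$, which is a contradiction.

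Given a flow, let $F$ be the function inside the norm in \eqref{uniform}. For $x\in X$, put $g_i(t)=f_i(T_tx)$ for $i\ge1$. Choose $g_0$ of modulus $1$ with $g_0(t)F(T_tx)=|F(T_tx)|$. Then \eqref{line} gives $\int_0^1|F(T_tx)|\,dt\le\eta(r)$. Integrating over $X$, we get $\norm F_1\le\eta(r)$. Since $|F|\le2$, it follows that $\norm F_2\le(2\eta(r))^{1/2}$. This proves \eqref{uniform}.

Conversely, suppose the family is resonant. Then there are real analytic functions $\Phi_0,\ldots,\Phi_k$ on $\R$, with $\Phi_j$ non-constant for some $j\ge1$, such that
\[
\sum_{i=0}^k\Phi_i(x+\g_i(s))=0\quad\text{on }\R\times U.
\]
If (i) fails, we can take affine functions. If (ii) fails, write $\sum c_ie^{z\g_i}=0$ with $c_j=1$ for some $j\ge1$, and take $\Phi_i(y)=\operatorname{Re}(c_ie^{zy})$.

Let $\psi$ be a probability density with compact support in $U$, and choose $L$ with $|\g_i|\le L/4$ on its support. Consider the translation flow on $\R/L\Z$, with $f_i=e(\nu\Phi_i)$ on $[-L/2,L/2)$. For $|x|<L/4$, the first integral in \eqref{uniform} equals $e(-\nu\Phi_0(x))$. So its norm is at least $2^{-1/2}$. On the other hand, $f_j\wk0$ as $\nu\to\infty$, so $\norm{A_rf_j}_2\to0$ for each fixed $r$. Thus the second integral tends to zero in $L^2$, and no $r$ satisfies \eqref{uniform} with $\eps=1/2$. \qed

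\section{Lower bounds.}\label{lower}

\subsection{Non-resonant families.}

\begin{proof}[Proof of Theorem \ref{szem}]
Use \eqref{form} with $U=(0,1)$ and $\psi=1$. If the theorem fails, there are sets $E_\nu\subseteq[0,1]$ with $|E_\nu|\ge\delta$ and $\Lambda_\psi(\one_{E_\nu},\ldots,\one_{E_\nu})\to0$. Pass to a subsequence with $\one_{E_\nu}\wk g$. Then $g\ge0$ and $\int_0^1g\ge\delta$, while $\Lambda_\psi(g,\ldots,g)=0$. But the function
\[
t\longmapsto\int_0^1\prod_{i=0}^kg(x+\g_i(t))\,dx
\]
is nonnegative and continuous on $[0,1]$, and it is at least $\delta^{k+1}$ at $t=0$. So its integral is positive, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scales}]
We may assume that $S$ has finite measure. Take the flow and the function $f$ from Theorem \ref{corr}, and put $\psi=\one_S/|S|$. By \eqref{rate} and the mean ergodic theorem,
\[
\lim_{\lambda\to\infty}\frac1{|S|}\int_S\int\prod_{i=0}^kT_{\lambda\g_i(s)}f\,d\mu\,ds=\Bigl(\int f\,d\mu\Bigr)^{k+1}\ge D^*(E)^{k+1}.
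\]
So for large $\lambda$, the inner integral exceeds $D^*(E)^{k+1}-\eps$ on a subset of $S$ of positive measure. The family $\{\lambda\g_1,\ldots,\lambda\g_k\}$ is non-resonant, and Theorem \ref{corr} applies at almost every point of that subset.
\end{proof}

\begin{proof}[Proof of Theorem \ref{question}(a)]
Take the flow and $f$ from Theorem \ref{corr}, and put $c(s)=\int f\prod_{i=1}^kT_{p_i(s)}f\,d\mu$. By \cite{BLM}, the averages of $\prod T_{p_i(s)}f$ converge in norm along every F\o lner sequence in $\R^d$, to a limit that does not depend on the sequence. For an ergodic flow and $\R$-independent polynomials, the limit along the cubes $[0,R]^d$ is the product of the integrals \cite[Theorem 1.2]{Po}.

Hence there exists $L$ such that the average of $c$ over every cube of side $L$ exceeds $D^*(E)^{k+1}-\eps$. In each such cube, $c$ exceeds this value on a set of positive measure. The family $\{p_1,\ldots,p_k\}$ is non-resonant, so by Theorem \ref{corr} the cube meets the set in the statement.
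\end{proof}

\subsection{A family of complexity one.}
Quadratic phases are the usual source of counterexamples to optimal lower bounds in discrete time; see \cite{BHK,Fr}. They are not uniformly continuous on $\R$, but a measurable set can still carry them.

\begin{proof}[Proof of Theorem \ref{question}(b)]
By \cite[Proposition 5.4]{Po}, the family $\{t,3t,t^2\}$ has the same flow complexity as $\{u_1,3u_1,u_2\}$. This is $1$ by \cite[Corollary 5.8 and Proposition 5.9]{Po}. Write $(p_0,p_1,p_2,p_3)=(0,t,3t,t^2)$, and let
\[
q_0(x)=2x^2+6x,\quad q_1(x)=-3x^2,\quad q_2(x)=x^2,\quad q_3(x)=-6x.
\]
Then $\sum_{i=0}^3q_i(x+p_i)=0$ identically. For small $\eta>0$ put
\[
g(x)=\frac12+\eta\sum_{i=0}^2\cos2\pi q_i(x)-\eta^4\cos2\pi q_3(x),\qquad E=\{x\colon\{x^6\}<g(x)\},
\]
where $\{\cdot\}$ is the fractional part.

For a non-constant real polynomial $q$, the averages of $e(q(x))$ over long intervals tend to zero, uniformly in the position of the interval. In particular $D^*(E)=1/2$. Suppose $t\notin\{0,1,3\}$, so that the $p_i$ are distinct. By the Vandermonde determinant, every nontrivial combination of the four polynomials $(x+p_i)^6$ has degree at least $3$. By Weyl's criterion, these four polynomials are equidistributed modulo $1$, independently of any finite set of polynomials of degree at most $2$. Hence $D^*(\bigcap_i(E-p_i))$ is the mean value in $x$ of $\prod_ig(x+p_i)$.

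Expand this product into multiples of $e\bigl(\sum_ic_i(x+p_i)^2+b_i(x+p_i)\bigr)$, where each $(c_i,b_i)$ is one of
\[
(0,0),\quad\pm(2,6),\quad\pm(3,0),\quad\pm(1,0),\quad\pm(0,6).
\]
Such a term has mean zero unless $\sum c_i=0$ and $2(c_1+3c_2)t+2c_3t^2+\sum b_i=0$. Outside a finite set of $t$, these conditions force
\[
(c_0,c_1,c_2,c_3)=c_2\,(2,-3,1,0)\quad\text{and}\quad\sum b_i=0.
\]
The terms with $c_2=0$ contribute $1/16+O(\eta^8)$, uniformly in $t$. Otherwise $c_2=\pm1$, and the phase is $\pm\sum q_i(x+p_i)=0$. These two terms contribute $2(\eta/2)^3(-\eta^4/2)=-\eta^7/8$. So if $\eta$ is small, then for all but finitely many $t$,
\[
D^*\Bigl(\bigcap_{i=0}^3(E-p_i)\Bigr)\le\frac1{16}-\frac{\eta^7}{16}=D^*(E)^4-\frac{\eta^7}{16}.\qedhere
\]
\end{proof}

\appendix
\section{Appendix: The correspondence principle.}\label{appendix}

We prove Theorem \ref{corr}. We use the weak-$*$ phase space of Morris \cite{Mo}, and we choose the ergodic measure as in \cite[Appendix A]{Po}. The new ingredient is the continuity of \eqref{form}.

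The set $\{g\in L^\infty(\R)\colon0\le g\le1\}$ is compact and metrizable in the weak-$*$ topology. The formula $T_tg=g(\cdot+t)$ defines a continuous flow on it. Let $X$ be the orbit closure of $\one_E$, and let $F(g)=\int_0^1g$. Then $F$ is continuous.

Average the point masses at $T_t\one_E$ over long intervals on which the density of $E$ tends to $D^*(E)$. A limit of these averages is an invariant measure that gives $F$ the integral $D^*(E)$. By ergodic decomposition, there is an ergodic measure $\mu$ on $X$ with $\int F\,d\mu\ge D^*(E)$. Take a generic point for $\mu$. Its orbit segments can be approximated arbitrarily well by orbit segments of $\one_E$. So there are intervals $I_N$, with lengths tending to infinity, such that
\begin{equation}\label{generic}
\frac1{|I_N|}\int_{I_N}H(T_t\one_E)\,dt\longrightarrow\int H\,d\mu\quad\text{for all }H\in C(X).
\end{equation}

Define the Borel function $f(g)=\limsup_{j\to\infty}j\int_0^{1/j}g$. By the Lebesgue differentiation theorem, for every $g\in X$ we have $f(T_tg)=g(t)$ for almost every $t$. By invariance of $\mu$, it follows that $\int f\,d\mu=\int F\,d\mu\ge D^*(E)$.

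Let $\{\g_1,\ldots,\g_k\}$ be non-resonant, and let $\psi\in L^1(U)$ be nonnegative. By Lemma \ref{criterion}, the function $H(g)=\Lambda_\psi(g,\ldots,g)$ is continuous on $X$. By Fubini's theorem and invariance,
\[
\int H\,d\mu=\int_U\psi(s)c(s)\,ds,\qquad\text{where }c(s)=\int\prod_{i=0}^kT_{\g_i(s)}f\,d\mu.
\]
Let $d_N(s)$ be the relative measure of $\bigcap_{i=0}^k(E-\g_i(s))$ in $I_N$. The left side of \eqref{generic} equals $\int\psi\,d_N+O(\norm\psi_1/|I_N|)$. Since $0\le d_N\le1$, Fatou's lemma gives
\[
\int_U\psi\,\limsup_{N\to\infty}d_N\ge\lim_{N\to\infty}\int_U\psi\,d_N=\int_U\psi\,c.
\]
This holds for every nonnegative $\psi$. Hence, for almost every $s$,
\[
D^*\Bigl(\bigcap_{i=0}^k\bigl(E-\g_i(s)\bigr)\Bigr)\ge\limsup_{N\to\infty}d_N(s)\ge c(s),
\]
which proves Theorem \ref{corr}. \qed

\small
\begin{thebibliography}{99}

\bibitem{Au} T. Austin, \emph{Norm convergence of continuous-time polynomial multiple ergodic averages}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 361--382.

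\bibitem{BHK} V. Bergelson, B. Host, and B. Kra, \emph{Multiple recurrence and nilsequences}, with an appendix by I. Ruzsa, Invent. Math. \textbf{160} (2005), 261--303.

\bibitem{BLM} V. Bergelson, A. Leibman, and C. G. Moreira, \emph{From discrete- to continuous-time ergodic theorems}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 383--426.

\bibitem{Bor} \'E. Borel, \emph{Sur les z\'eros des fonctions enti\`eres}, Acta Math. \textbf{20} (1897), 357--396.

\bibitem{Bou} J. Bourgain, \emph{A nonlinear version of Roth's theorem for sets of positive density in the real line}, J. Analyse Math. \textbf{50} (1988), 169--181.

\bibitem{Ca} S. Campanato, \emph{Propriet\`a di una famiglia di spazi funzionali}, Ann. Scuola Norm. Sup. Pisa \textbf{18} (1964), 137--160.

\bibitem{CGL} X. Chen, J. Guo, and X. Li, \emph{Two bipolynomial Roth theorems in $\R$}, J. Funct. Anal. \textbf{281} (2021).

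\bibitem{Ch1} M. Christ, \emph{On trilinear oscillatory integral inequalities and related topics}, preprint (2020).

\bibitem{Ch2} M. Christ, \emph{On implicitly oscillatory quadrilinear integrals}, preprint (2022).

\bibitem{Ch3} M. Christ, \emph{A three term sublevel set inequality}, preprint (2022).

\bibitem{DGR} P. Durcik, S. Guo, and J. Roos, \emph{A polynomial Roth theorem on the real line}, Trans. Amer. Math. Soc. \textbf{371} (2019), 6973--6993.

\bibitem{Fr} N. Frantzikinakis, \emph{Multiple ergodic averages for three polynomials and applications}, Trans. Amer. Math. Soc. \textbf{360} (2008), 5435--5475.

\bibitem{FKW} H. Furstenberg, Y. Katznelson, and B. Weiss, \emph{Ergodic theory and configurations in sets of positive density}, Mathematics of Ramsey theory, Springer, 1990, 184--198.

\bibitem{Ge} P. G\'erard, \emph{Mesures semi-classiques et ondes de Bloch}, S\'eminaire sur les \'Equations aux D\'eriv\'ees Partielles 1990--1991, \'Ecole Polytechnique, 1991.

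\bibitem{JMR} J.-L. Joly, G. M\'etivier, and J. Rauch, \emph{Trilinear compensated compactness and nonlinear geometric optics}, Ann. of Math. \textbf{142} (1995), 121--169.

\bibitem{Ke} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan, and J. Wright, \emph{The multilinear circle method and a question of Bergelson}, preprint (2024).

\bibitem{KMPW} B. Krause, M. Mirek, S. Peluse, and J. Wright, \emph{Polynomial progressions in topological fields}, Forum Math. Sigma \textbf{12} (2024).

\bibitem{MPP} D. Mar\'{\i}n, J. V. Pereira, and L. Pirio, \emph{On planar webs with infinitesimal automorphisms}, Inspired by S. S. Chern, World Scientific, 2006, 351--364.

\bibitem{Mo} I. D. Morris, \emph{A note on configurations in sets of positive density which occur at all large scales}, arXiv:1301.4209.

\bibitem{PP} J. V. Pereira and L. Pirio, \emph{An invitation to web geometry}, Springer, 2015.

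\bibitem{Po} A. Potts, \emph{Multiple ergodic averages for flows and an application}, Illinois J. Math. \textbf{55} (2011), 589--621; arXiv:0910.3687. Statement numbers refer to the arXiv version.

\bibitem{Ta} L. Tartar, \emph{H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 193--230.

\end{thebibliography}
\end{document}
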